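\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[a4paper,hmargin=2.8cm,vmargin={3.5cm,3.2cm}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\capacity}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\numberwithin{equation}{section}

\begin{document}

\title[Faber-type expansions on arbitrary continua]
{Norms of Faber-type expansions on arbitrary continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuum $K$ in the plane carries a polynomial expansion,
with one polynomial of each degree, whose partial sums satisfy
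\[
\|\Sigma_nf\|_K\leq C\log^6(n+2)\,\|f\|_K
\]
with an absolute constant $C$. The Faber series loses a power of $n$ on some
continua, and we show that every interpolation process does so on the Koch
snowflake. The least norm of a single projection onto the polynomials of degree
at most $n$ is of exact order $\log n$, uniformly over all continua. On
quasidisks we give an explicit expansion which attains this order in all degrees
at once. The proofs combine weighted Faber polynomials with an inequality for
the reproducing kernels of an arbitrary measure.
\end{abstract}
\maketitle

\section{Introduction}
\noindent Let $K\subset\bC$ be a continuum, that is, a compact connected set
with more than one point. We write $\|\cdot\|_K$ for the supremum norm,
$\calP_n$ for the polynomials of degree at most $n$, and $P(K)$ for the closure
of the polynomials in $C(K)$. A \emph{polynomial expansion} on $K$ consists of
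polynomials $Q_k$ of exact degree $k=0,1,\ldots$ and bounded linear functionals
$b_k$ on $P(K)$ with $b_k(Q_j)=\delta_{jk}$. Its partial sums
\[
\Sigma_nf\coloneqq\sum_{k=0}^nb_k(f)Q_k
\]
are projections onto $\calP_n$, so that
\begin{equation}\label{eq:lebesgue}
\|f-\Sigma_nf\|_K\leq(1+\|\Sigma_n\|)E_n(f),\qquad
E_n(f)\coloneqq\min_{p\in\calP_n}\|f-p\|_K.
\end{equation}
For the Taylor series on a disk and the Chebyshev series on an interval, the
\emph{Lebesgue constants} $\|\Sigma_n\|$ grow like $\log n$. The problem of
finding a substitute for these series on a general set goes back to Faber
\cite{faber}; see \cite{gaier-book,suetin} for its history.

Faber's solution uses the unbounded component $\Omega$ of
$\overline{\bC}\setminus K$ and the conformal map
$\psi\colon\{|w|>1\}\to\Omega$ with $\psi(w)/w\to\capacity(K)$ at infinity. We
put $\phi=\psi^{-1}$ and $\Gamma_r=\psi(\{|w|=r\})$. The Faber polynomials
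$F_k$ are generated by
\begin{equation}\label{eq:generating}
\frac{w\psi'(w)}{\psi(w)-z}=\sum_{k=0}^\infty F_k(z)w^{-k},\qquad z\in K,\quad |w|>1.
\end{equation}
They have leading term $\capacity(K)^{-k}z^k$ and satisfy
$F_k(\psi(w))=w^k+O(1/w)$. Hence every polynomial $p$ equals
$\sum_ka_k(p)F_k$, where $a_k(p)$ is the coefficient of $w^k$ in the Laurent
series of $p\circ\psi$.

How well the Faber series performs depends on the boundary. Its Lebesgue
constants are $O(\log n)$ for curves of bounded rotation \cite{kp} and for
piecewise Dini-smooth curves \cite{gaier99}, and $O(\log^2n)$ for chord-arc
curves \cite{lvw}. For a general continuum, K\"ovari and Pommerenke \cite{kp}
obtained $O(n^\alpha)$ with some $\alpha<1/2$. They also showed that
$\|F_n\|_K>n^{0.138}$ may hold for infinitely many $n$, and Gaier
\cite{gaier99} found power growth on a quasidisk. Such growth passes to the
partial sums. Indeed, let $T_n$ be the monic Chebyshev polynomial of $K$.
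Applying $\Sigma_n-\Sigma_{n-1}$ to $T_n$ gives
\[
\|\Sigma_n\|+\|\Sigma_{n-1}\|\geq\|F_n\|_K\frac{\capacity(K)^n}{\|T_n\|_K},
\]
and $\|T_n\|_K=O(\capacity(K)^n\log n)$ by a theorem of Andrievskii
\cite{andrievskii}.

Mi\~na-D\'iaz, Rubin and Wennman \cite{mdrw} recently showed that corners
impose no asymptotic cost on $\|T_n\|_K$, although they may raise $\|F_n\|_K$.
Their tool, used for arcs in \cite{berw}, is a weighted version of the Faber
polynomials. One is led to ask whether the power loss in the Faber series is
likewise a defect of the $F_n$, or whether rough sets admit no good expansion at
all. Our main result says that no continuum forces a power loss. Throughout,
$C$ and $c$ denote positive absolute constants, which may change from line to
line.

\begin{thm}\label{thm:main}
Every continuum $K$ carries a polynomial expansion such that the $b_k$ are
complex measures on $K$ and
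\[
\|\Sigma_nf\|_K\leq C\log^6(n+2)\,\|f\|_K,\qquad f\in C(K),\quad n\geq0.
\]
In particular, $\Sigma_nf\to f$ uniformly on $K$ whenever $E_n(f)\log^6n\to0$.
\end{thm}

We know of no earlier expansion on general continua with a bound better than a
power of $n$. The same is true for a single projection onto $\calP_n$, for
which the general theorem of Kadec and Snobar \cite{ks} gives $\sqrt{n+1}$. For
single projections we find the exact order.

\begin{thm}\label{thm:projection}
Let $K$ be a continuum and let $n\geq1$. All norms are taken with respect to
$\|\cdot\|_K$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There is a probability measure $\mu$ on $K$ for which the orthogonal
projection of $L^2(\mu)$ onto $\calP_n$ has norm at most $62\log(n+1)$ on $C(K)$.
\item Every projection of $\calP_{2n}$ onto $\calP_n$ has norm at least
$c\log(n+1)$.
\end{enumerate}
\end{thm}

Part (ii) extends the theorem of Kharshiladze and Lozinskii \cite{cheney} to
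all continua. By uniform boundedness, it shows that on every continuum each
polynomial expansion, and each Lagrange interpolation process, diverges for
some $f\in P(K)$. Thus the exponent $6$ in Theorem~\ref{thm:main} cannot be
replaced by a number less than $1$ for any $K$. We do not expect $6$ to be
optimal, and we do not know whether $1$ is always possible. It is possible on
every quasidisk, and there the expansion is explicit.

\begin{thm}\label{thm:quasidisk}
Let $K$ be a closed Jordan domain bounded by a quasicircle. The polynomials
\[
Q_k=\frac1{k+1}\sum_{j=0}^kF_jF_{k-j},\qquad k\geq0,
\]
and their coordinate functionals form a polynomial expansion on $K$ with
$\|\Sigma_n\|\leq C_K\log(n+1)$ for $n\geq1$, where $C_K$ depends only on $K$.
\end{thm}

The other classical source of expansions is interpolation, in the form of
Newton series. Our last result shows that it cannot yield
Theorem~\ref{thm:main}, however the nodes are chosen.

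\begin{thm}\label{thm:interpolation}
Let $n\geq1$, let $z_0,\ldots,z_n$ be distinct points of a continuum $K$, and
let $\ell_0,\ldots,\ell_n$ be their fundamental Lagrange polynomials. Then
\begin{equation}\label{eq:interpolation}
\max_{z\in K}\sum_{j=0}^n|\ell_j(z)|\geq
c\,\frac{\operatorname{length}(\Gamma_{1+1/n})}{\diam(K)\log(n+1)}.
\end{equation}
If $K$ is the closed domain bounded by the Koch snowflake, the left-hand side
is at least $cn^\gamma$ for an absolute constant $\gamma>0$.
\end{thm}

To prove Theorem~\ref{thm:main} we treat each dyadic block of degrees
separately. Inside a block, the Faber series behaves well \emph{modulo
polynomials of lower degree}, so the power loss comes from the interaction
between blocks. We remove this interaction by taking
\[
Q_k=F_k-S_NF_k,\qquad N<k\leq2N+1,\quad N=2^j-1,
\]
where $S_N$ is the orthogonal projection onto $\calP_N$ for one measure $\mu$
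on $K$. The main task is to find a measure for which all these $S_N$ are small
in the supremum norm. We show that the Lebesgue functions of \emph{every}
measure are $O(\log n)$ in the mean. A minimax argument then produces a measure
for which a logarithmic bound holds at every point.

\section{Constructing the expansion}\label{sec:construction}
\noindent In this section we derive Theorem~\ref{thm:main} from two lemmas,
which are proved in Sections~\ref{sec:kernels} and \ref{sec:levels}.

Let $\mu$ be a probability measure whose support is compact and infinite, and
let $p_0,p_1,\ldots$ be its orthonormal polynomials. The orthogonal projection
$S_n$ onto $\calP_n$ has the kernel and the Lebesgue function
\[
\calK_n(z,\zeta)=\sum_{j=0}^np_j(z)\overline{p_j(\zeta)},\qquad
\Lambda_n^\mu(z)=\int|\calK_n(z,\zeta)|\,d\mu(\zeta).
\]
If $\mu$ is supported in $K$, the norm $\|S_n\|$ on $C(K)$ is at most
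$\max_K\Lambda_n^\mu$.

\begin{lem}\label{lem:mean}
For every such $\mu$ and every $n\geq1$,
\[
\|\Lambda_n^\mu\|_{L^2(\mu)}\leq A_n\coloneqq30\log_2(n+1).
\]
\end{lem}

For a complex measure $\nu$ on $K$, we denote its total variation by $\|\nu\|$
and put $\hat\nu(\zeta)=\int(\zeta-z)^{-1}d\nu(z)$.

\begin{lem}\label{lem:cauchy}
Let $K$ be a continuum, $n\geq1$ and $r=1+1/n$. If $\nu$ is a complex measure
on $K$ which annihilates $\calP_{n-1}$, then
\[
\int_{\Gamma_r}|\hat\nu(\zeta)|\,|d\zeta|\leq C\log(n+1)\,\|\nu\|.
\]
\end{lem}

We pass from bounds in the mean to uniform bounds by a change of density. This
device is familiar in the study of projection constants, see \cite{ktj}. Here
it is carried out with the following minimax inequality.

\begin{thm*}[Ky Fan \cite{fan}]
Let $X$ be a nonempty compact convex subset of a Hausdorff topological vector
space. Let $\Phi\colon X\times X\to\mathbb R$ be lower semicontinuous in the
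first variable and concave in the second. If $\Phi(\sigma,\sigma)\leq A$ for
all $\sigma\in X$, then there is $\sigma\in X$ with $\Phi(\sigma,\tau)\leq A$
for all $\tau\in X$.
\end{thm*}

\begin{lem}\label{lem:measure}
Let $K$ be an infinite compact set, and let $c_n\geq0$ satisfy
$\sum_{n\geq1}c_n\leq1$. There is a probability measure $\mu$ on $K$, with
infinite support, such that
\[
\sum_{n\geq1}c_n\bigl(\Lambda_n^\mu(z)/A_n\bigr)^2\leq2,\qquad z\in K.
\]
\end{lem}

\begin{proof}
Let $X$ be the set of probability measures on $K$ with the weak-star topology.
Fix $\mu_0\in X$ with infinite support, and put
$\tilde\sigma=(\sigma+\mu_0)/2$ for $\sigma\in X$. The Gram matrix of
$1,z,\ldots,z^n$ in $L^2(\tilde\sigma)$ is invertible and depends continuously
on $\sigma$. Hence $\Lambda_n^{\tilde\sigma}(z)$ is continuous on $X\times K$.
For $J\geq1$ set
\[
\Phi_J(\sigma,\tau)=\sum_{n=1}^Jc_nA_n^{-2}\int(\Lambda_n^{\tilde\sigma})^2\,d\tau.
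\]
This function is continuous in $\sigma$ and affine in $\tau$. Since
$\sigma\leq2\tilde\sigma$, Lemma~\ref{lem:mean} gives
$\Phi_J(\sigma,\sigma)\leq2$. By Ky Fan's theorem the closed sets
\[
\{\sigma\in X:\Phi_J(\sigma,\delta_z)\leq2\text{ for all }z\in K\}
\]
are nonempty. They decrease with $J$, so they have a common point $\sigma$, and
we take $\mu=\tilde\sigma$.
\end{proof}

Choosing a single $c_n$ equal to $1$ gives
$\|S_n\|\leq\sqrt2A_n\leq62\log(n+1)$. This proves
Theorem~\ref{thm:projection}(i).

Below we use two standard facts repeatedly. The first is the Bernstein--Walsh
inequality
\begin{equation}\label{eq:bw}
|p(\psi(w))|\leq|w|^n\|p\|_K,\qquad p\in\calP_n,\quad|w|>1.
\end{equation}
The second is that retaining at most $n+1$ consecutive terms of a Fourier
series defines an operator of norm at most $C\log(n+2)$ on both $L^1$ and
$L^\infty$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
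Put $N_j=2^j-1$ for $j\geq0$. We apply Lemma~\ref{lem:measure} with
$c_{N_j}=1/(j(j+1))$ for $j\geq1$, and $c_n=0$ for all other $n$. As
$A_{N_j}=30j$, the resulting measure $\mu$ satisfies
\begin{equation}\label{eq:dyadic}
\|S_0\|=1,\qquad\|S_{N_j}\|\leq60j^2,\quad j\geq1.
\end{equation}
Let $Q_0=1$ and $b_0(f)=\int f\,d\mu$. For $N_j<k\leq N_{j+1}$ define
\[
Q_k=F_k-S_{N_j}F_k,\qquad b_k(f)=a_k(S_{N_{j+1}}f).
\]
Then $Q_k$ has degree $k$, and $b_k$ is a bounded functional on $C(K)$.

We check that $b_k(Q_l)=\delta_{kl}$ for $N_j<k\leq N_{j+1}$. If $l>N_{j+1}$,
then $Q_l$ is orthogonal to $\calP_{N_{j+1}}$, so $b_k(Q_l)=0$. If
$l\leq N_{j+1}$, then $b_k(Q_l)=a_k(Q_l)$. This equals $a_k(F_l)=\delta_{kl}$,
because $Q_l-F_l\in\calP_{N_j}$. Finally, $b_0(Q_l)=\delta_{0l}$ by
orthogonality.

Now let $N=N_j$ and $N'=N_{j+1}=2N+1$. Given $f\in C(K)$, put $p=S_{N'}f$.
Since $I-S_N$ annihilates $F_0,\ldots,F_N$,
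\[
\sum_{N<k\leq N'}b_k(f)Q_k=(I-S_N)p=S_{N'}f-S_Nf.
\]
By induction $\Sigma_{N_j}=S_{N_j}$ for all $j$. Consequently, for
$N<n\leq N'$,
\begin{equation}\label{eq:partial}
\Sigma_nf=S_Nf+(I-S_N)v,\qquad v\coloneqq\sum_{N<k\leq n}a_k(p)F_k.
\end{equation}

It remains to estimate the distance from $v$ to $\calP_N$. Let $r=1+1/(N+1)$
and $h(w)=\sum_{N<k\leq n}a_k(p)w^k$. By \eqref{eq:bw} we have
$|p\circ\psi|\leq e^2\|p\|_K$ on $|w|=r$, and $h$ is a segment of the Fourier
series of $p\circ\psi$ on this circle. Hence
\[
\max_{|w|=r}|h(w)|\leq C\log(n+2)\|p\|_K.
\]
Let $\nu$ be a measure on $K$ which annihilates $\calP_N$. Both
$v-h\circ\phi$ and $\hat\nu$ are analytic in $\Omega$ and vanish at infinity,
so their product integrates to zero over $\Gamma_r$. By Cauchy's formula,
\[
\int v\,d\nu=\frac1{2\pi i}\int_{\Gamma_r}v\hat\nu\,d\zeta
=\frac1{2\pi i}\int_{\Gamma_r}(h\circ\phi)\hat\nu\,d\zeta.
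\]
Lemma~\ref{lem:cauchy}, with $N+1$ in place of $n$, and the Hahn--Banach theorem
now give
\[
E_N(v)\leq C\log^2(n+2)\|p\|_K.
\]
Since $\|(I-S_N)v\|_K\leq(1+\|S_N\|)E_N(v)$, it follows from
\eqref{eq:partial} that
\[
\|\Sigma_n\|\leq\|S_N\|+C\log^2(n+2)\,(1+\|S_N\|)\,\|S_{N'}\|.
\]
As $j\leq\log_2n$, the required bound follows from \eqref{eq:dyadic}. The
statement on convergence is a consequence of \eqref{eq:lebesgue}.
\end{proof}

\section{Reproducing kernels of arbitrary measures}\label{sec:kernels}
\noindent We now prove Lemma~\ref{lem:mean}. Fix $\mu$ and $n$, and write
$\calK=\calK_n$. The measure $|\calK|^2d\mu\,d\mu$ has mass $n+1$, and our
first aim is to show that only a bounded part of this mass lies away from the
diagonal. On the real line, bounds of this type follow from the
Christoffel--Darboux formula, see Breuer and Duits \cite{bd}. Finski
\cite{finski} proved asymptotic concentration on the diagonal for
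Bernstein--Markov measures. We need an estimate which holds for all measures,
at every location and scale.

\begin{lem}\label{lem:chordal}
For every $a\in\bC$ and $s>0$,
\[
\iint\frac{s^2|z-\zeta|^2}{(s^2+|z-a|^2)(s^2+|\zeta-a|^2)}\,
|\calK(z,\zeta)|^2\,d\mu(z)d\mu(\zeta)\leq\frac{n+1}{n+2}.
\]
\end{lem}

\begin{proof}
After an affine change of variable we may take $a=0$ and $s=1$. Let $T$ be the
operator on $L^2(\mu)$ with kernel
\[
\calK(z,\zeta)\frac{1+z\bar\zeta}{\sqrt{(1+|z|^2)(1+|\zeta|^2)}}.
\]
This kernel is the sum of the products $u(z)\overline{u(\zeta)}$, where $u$
runs through the functions $p_j/\sqrt{1+|z|^2}$ and $zp_j/\sqrt{1+|z|^2}$,
$0\leq j\leq n$. Hence $T$ is positive and has trace $n+1$. All these functions
lie in $(1+|z|^2)^{-1/2}\calP_{n+1}$, so $T$ has rank at most $n+2$. The
Cauchy--Schwarz inequality for the eigenvalues gives
$\operatorname{tr}T^2\geq(n+1)^2/(n+2)$. By the identity
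\[
|1+z\bar\zeta|^2+|z-\zeta|^2=(1+|z|^2)(1+|\zeta|^2),
\]
the integral in the lemma equals $n+1-\operatorname{tr}T^2$, and the claim
follows.
\end{proof}

To sum this estimate over scales, we repeatedly halve the measure
$\calK(z,z)d\mu(z)$. Only about $\log_2n$ steps are needed, whatever the
geometry of the support. Pairs of nearby points on opposite sides of a cut are
handled by averaging over shifted dyadic grids, as in \cite{ntv}.

\begin{proof}[Proof of Lemma \ref{lem:mean}]
By affine invariance we may assume that the support of $\mu$ lies in $[1,2)^2$
and has diameter at most $1/4$. For $t\in[0,1)^2$, let $\mathcal D_t$ consist of
the square $t+[0,2)^2$, which contains the support, and all its half-open
dyadic subsquares. Call a pair $(z,\zeta)$ \emph{good} if $z=\zeta$, or if both
points lie in one square of $\mathcal D_t$ of side less than $8|z-\zeta|$. Let
$k_t(z,\zeta)$ equal $|\calK(z,\zeta)|$ for good pairs and $0$ otherwise.

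Given distinct points $z,\zeta$ of the support, let $s\leq1$ be the power of two
in $[4|z-\zeta|,8|z-\zeta|)$. The set of $t$ for which the two points lie in
different squares of side $s$ has area at most $\sqrt2|z-\zeta|/s<1/2$.
Therefore
\begin{equation}\label{eq:average}
|\calK(z,\zeta)|\leq2\int_{[0,1)^2}k_t(z,\zeta)\,dt.
\end{equation}

Fix $t$ and put $d\kappa=\calK(z,z)d\mu$. This measure has mass $n+1$. Its atoms
have mass at most $1$, since
\[
\calK(z,z)=\int|\calK(z,\zeta)|^2d\mu(\zeta)\geq\calK(z,z)^2\mu(\{z\}).
\]
For a Borel set $E$, let $N(E)$ be the norm on $L^2(\mu)$ of the operator with
kernel $k_t1_{E\times E}$. We claim that for $j\geq1$,
\begin{equation}\label{eq:induction}
\kappa(E)\leq2^j\implies N(E)\leq2+13(j-1).
\end{equation}

If $\kappa(E)\leq2$, then the inequality
$|\calK(z,\zeta)|^2\leq\calK(z,z)\calK(\zeta,\zeta)$ shows that the
Hilbert--Schmidt norm of this operator is at most $2$. Suppose next that
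$2<\kappa(E)\leq2^j$ and that \eqref{eq:induction} holds for $j-1$. The squares
$Q\in\mathcal D_t$ with $\kappa(E\cap Q)>\kappa(E)/2$ form a nonempty nested
chain. The chain is finite, because $\kappa$ has no atom of mass greater than
$1$. Let $Q$ be its smallest member, with center $a$ and side $s$. We split $E$
into five pieces, namely $E\setminus Q$ and the intersections of $E$ with the
four children of $Q$. Each piece has $\kappa$-measure at most $2^{j-1}$. So the
block diagonal part of our operator has norm at most $2+13(j-2)$.

Consider a good pair whose points lie in different pieces. One of them, say $z$,
belongs to $Q$. Any square of $\mathcal D_t$ containing both points contains
$Q$, so $s<8|z-\zeta|$. Since $|z-a|\leq s/\sqrt2$, we get
\[
s^2+|z-a|^2\leq\tfrac32s^2,\qquad
s^2+|\zeta-a|^2\leq\bigl(64+(1+4\sqrt2)^2\bigr)|z-\zeta|^2\leq109|z-\zeta|^2.
\]
The fraction in Lemma~\ref{lem:chordal} is therefore at least $1/169$ for such
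pairs. Hence the remaining part of the operator has Hilbert--Schmidt norm at
most $13$, and \eqref{eq:induction} is proved.

With $j=\lceil\log_2(n+1)\rceil$ we obtain
$N(\bC)\leq2+13\log_2(n+1)\leq A_n/2$. By \eqref{eq:average}, the operator with
kernel $|\calK|$ has norm at most $A_n$ on $L^2(\mu)$. It maps the constant $1$
to $\Lambda_n^\mu$, which proves the lemma.
\end{proof}

\section{Distortion along level curves}\label{sec:levels}
\noindent Here we prove Lemma~\ref{lem:cauchy} and the lower bound in
Theorem~\ref{thm:projection}. Let $K$ be a continuum of diameter $D$, let
$n\geq1$, and put $r=1+1/n$. We write $\Delta(z,R)$ for an open disk and $dA$
for area measure.

We first collect some classical estimates, see \cite{pommerenke,ransford}. The
theorems of Koebe and Bieberbach give, for $|w|>1$,
\begin{equation}\label{eq:koebe}
\frac14\leq\frac{\dist(\psi(w),K)}{(|w|-1)|\psi'(w)|}\leq4,\qquad
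\left|\frac{\psi''(w)}{\psi'(w)}\right|\leq\frac4{|w|-1}.
\end{equation}
We have $D/4\leq\capacity(K)\leq D$, and L\"owner's inequality states that
$|\psi'(w)|\geq\capacity(K)(1-|w|^{-2})$. If $\omega$ is the equilibrium
measure of $K$, then
\begin{equation}\label{eq:green}
g(\zeta)\coloneqq\int\log|\zeta-x|\,d\omega(x)-\log\capacity(K)
\end{equation}
equals $\log|\phi|$ in $\Omega$ and vanishes elsewhere. In particular,
$\dist(\psi(w),K)\leq|w|\capacity(K)$. Together these facts show that
\begin{equation}\label{eq:range}
cD/n^2\leq|\psi(w)-z|\leq(1+|w|)D,\qquad z\in K,\quad|w|\geq1+\tfrac1{2n}.
\end{equation}

For $z\in K$ and $t>1$ we set
\[
I_z(t)=\int_0^{2\pi}\left|\frac{\psi'(te^{i\theta})}{\psi(te^{i\theta})-z}\right|^2d\theta.
\]
The next estimate is essentially due to Andrievskii \cite{andrievskii}.

\begin{lem}\label{lem:collar}
Let $U_n=\{1+\frac1{2n}<|w|<r\}$. For every $z\in K$,
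\[
I_z(r)\leq2n\int_{\psi(U_n)}\frac{dA(\zeta)}{|\zeta-z|^2}\leq Cn\log(n+1).
\]
\end{lem}

\begin{proof}
The function $\psi'/(\psi-z)$ is analytic in $|w|>1$ and at infinity, so $I_z$
is decreasing. The area integral equals $\int_{1+1/(2n)}^rI_z(t)\,t\,dt$, which
gives the first inequality. The second follows from \eqref{eq:range} by using
polar coordinates centered at $z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cauchy}]
By \eqref{eq:koebe} we have $|\psi'/(\psi-z)|\leq4n$ on $|w|=r$ for $z\in K$.
This settles the case $n\leq3$, so let $n\geq4$. Put
$u=(\hat\nu'\circ\psi)(\psi')^2$. Since $\nu$ annihilates $\calP_{n-1}$, we have
$u(w)=O(w^{-n-2})$ at infinity. Thus, by Lemma~\ref{lem:collar}, for $t\geq r$,
\begin{equation}\label{eq:decay}
\int_0^{2\pi}|u(te^{i\theta})|\,d\theta
\leq\Bigl(\frac rt\Bigr)^{n+2}\int_0^{2\pi}|u(re^{i\theta})|\,d\theta
\leq C\Bigl(\frac rt\Bigr)^{n+2}n\log(n+1)\|\nu\|.
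\end{equation}
The second estimate in \eqref{eq:koebe} gives
$|\psi'(re^{i\theta})|\leq(n(t-1))^4|\psi'(te^{i\theta})|$. Integrating the
derivative of $\hat\nu\circ\psi$ along a ray, we find that
\[
|\hat\nu(\psi(re^{i\theta}))\psi'(re^{i\theta})|
\leq\int_r^\infty(n(t-1))^4|u(te^{i\theta})|\,dt.
\]
We integrate over $\theta$, use \eqref{eq:decay}, and substitute $s=n(t-1)$.
The result is
\[
\int_{\Gamma_r}|\hat\nu|\,|d\zeta|
\leq C\log(n+1)\|\nu\|\int_1^\infty\frac{s^4\,ds}{(1+s/n)^{n+2}}.
\]
For $n\geq4$ we have $(1+s/n)^{n+2}\geq\binom{n+2}6(s/n)^6\geq cs^6$, so the last
integral is at most $C$.
\end{proof}

The logarithm in Lemma~\ref{lem:collar} is harmless for
Theorem~\ref{thm:main}, but it would cancel the lower bound we seek in
Theorem~\ref{thm:projection}. In the spirit of \cite{mdrw}, we remove it with a
weight which is small on the troublesome parts of the level curve and is
normalized at infinity. The weight is built from $\omega$, and we need to know
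that $\omega$ grows at a definite rate.

\begin{lem}\label{lem:growth}
Let $z\in K$ and $\delta=\dist(z,\Gamma_r)$. If $\delta\leq R\leq6D$, then
\[
n\,\omega(\Delta(z,2R))\geq c\sqrt{R/\delta}.
\]
\end{lem}

\begin{proof}
If $R>D/2$, the left-hand side equals $n$, and the claim follows from
\eqref{eq:range}. Let $R\leq D/2$. Denote by $M(t)$ the maximum and by $m(t)$
the mean of $g$ on the circle $|\zeta-z|=t$. As $g$ is nonnegative and
subharmonic with $g(z)=0$, the formulas of Poisson and Jensen give
\[
m(t)\leq M(t)\leq3m(2t),\qquad m(t)=\int_0^t\omega(\Delta(z,s))\frac{ds}s.
\]
Every circle about $z$ of radius less than $R$ meets $K$, where $g$ vanishes.
Hence the Beurling--Nevanlinna theorem \cite[Section~4.5]{ransford} yields
\begin{equation}\label{eq:beurling}
M(t)\leq\frac4\pi\arctan\sqrt{t/R}\;M(R)\leq2\sqrt{t/R}\,M(R),\qquad0<t\leq R.
\end{equation}
In particular $m(R/144)\leq M(R)/6$, while $m(2R)\geq M(R)/3$. Therefore
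\[
\tfrac16M(R)\leq m(2R)-m(R/144)\leq\omega(\Delta(z,2R))\log288.
\]
It remains to apply \eqref{eq:beurling} with $t=\delta$ and to note that
$M(\delta)\geq\log r\geq1/(2n)$.
\end{proof}

\begin{lem}\label{lem:weight}
There is a function $G$, analytic in $|w|>r$ and at infinity and continuous in
$|w|\geq r$, such that $G(\infty)=1$ and
\[
\int_{|w|=r}|G(w)|\left|\frac{\psi'(w)}{\psi(w)-z}\right|^4|dw|\leq Cn^3,\qquad z\in K.
\]
\end{lem}

\begin{proof}
For $|w|=r$ put $\rho(w)=|\psi'(w)|/n$. We begin with the estimate
\begin{equation}\label{eq:area}
n\int_X\rho^2\,|dw|\leq CR^2,\qquad X=\{|w|=r:|\psi(w)-z|<R\},
\end{equation}
valid for $z\in K$ and $R>0$. If $w\in X$, then $\rho(w)\leq4R$ by
\eqref{eq:koebe}. By Koebe's growth theorem, $\psi$ maps
$\Delta_w=\Delta(w,\frac1{2n})$ into
$\Delta(\psi(w),2\rho(w))\subset\Delta(z,9R)$. The mean value inequality gives
$\rho(w)^2\leq\frac4\pi\int_{\Delta_w}|\psi'|^2dA$. A given point belongs to
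$\Delta_w$ only for $w$ in an arc of length at most $\pi/n$. Since $\psi$ is
injective, integration over $X$ proves \eqref{eq:area}.

Define a smooth positive function on the circle $|w|=r$ by
\[
B(w)=n\rho(w)^4\int\frac{d\omega(x)}{|\psi(w)-x|^4}.
\]
Fix $z\in K$, and let $\delta=\dist(z,\Gamma_r)$ and $R_j=2^j\delta$. We split
the circle into the sets
\[
X_j=\{|w|=r:R_j/2\leq|\psi(w)-z|<R_j\},\qquad j\geq1.
\]
By \eqref{eq:range}, $X_j$ is empty unless $R_j\leq6D$. If $w\in X_j$ and
$x\in\Delta(z,2R_j)$, then $|\psi(w)-x|\leq3R_j$. So Lemma~\ref{lem:growth}
gives $B\geq c\,2^{j/2}\rho^4/R_j^4$ on $X_j$, and hence
\[
B^{-1/2}\frac{\rho^4}{|\psi-z|^4}\leq C\,2^{-j/4}\frac{\rho^2}{R_j^2}
\quad\text{on }X_j.
\]
Applying \eqref{eq:area} and summing over $j$, we obtain
\begin{equation}\label{eq:self}
\int_{|w|=r}B(w)^{-1/2}\frac{n\rho(w)^4}{|\psi(w)-z|^4}\,|dw|\leq C,\qquad z\in K.
\end{equation}

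We now integrate \eqref{eq:self} with respect to $d\omega(z)$. By the
definition of $B$, this gives $\int_{|w|=r}B^{1/2}|dw|\leq C$. By Jensen's
inequality, the geometric mean $\beta$ of $B^{1/2}$ over the circle is at most
$C$. Let $G$ be the outer function in $|w|>r$ with boundary modulus
$\beta B^{-1/2}$ and $G(\infty)>0$. Then $G(\infty)=1$, and $G$ is continuous up
to the circle because $B$ is smooth. The required bound is \eqref{eq:self}
multiplied by $\beta n^3$.
\end{proof}

With this weight we can transplant the classical argument on the circle, which
averages Fej\'er's polynomials over rotations. See \cite{cheney} for that
argument and \cite{berman} for earlier work with Faber polynomials.

\begin{proof}[Proof of Theorem \ref{thm:projection}]
Part (i) was proved in Section~\ref{sec:construction}. For (ii), take $G$ from
Lemma~\ref{lem:weight}. For a polynomial $h$ and $z\in K$, define
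\[
\calF h(z)=\frac1{2\pi in^3}\int_{|w|=r}G(w)h(w)
\left(\frac{w\psi'(w)}{\psi(w)-z}\right)^4\frac{dw}w.
\]
The lemma shows that
\begin{equation}\label{eq:operator}
\|\calF h\|_K\leq C\max_{|w|=r}|h(w)|.
\end{equation}
Let $V_k=\calF(w^k)$. By \eqref{eq:generating}, $n^3V_k$ is the coefficient of
$w^{-k}$ in $G(w)(\sum_jF_jw^{-j})^4$. Since $G(\infty)=1$, it is a polynomial of
degree $k$, and
\begin{equation}\label{eq:diagonal}
a_k(V_k)=n^{-3}\binom{k+3}3.
\end{equation}

Fej\'er's polynomial
\[
H(w)=\sum_{k=0}^{2n}H_kw^k\coloneqq\sum_{j=1}^n\frac{w^{n-j}-w^{n+j}}j
\]
satisfies $|H(e^{it})|=2|\sum_{j=1}^nj^{-1}\sin jt|\leq C$. Hence, by
\eqref{eq:operator}, the polynomials
\[
u_\theta=\sum_{k=0}^{2n}H_kr^{-k}e^{-ik\theta}V_k\in\calP_{2n}
\]
satisfy $\|u_\theta\|_K\leq C$ for all $\theta$. Let $L$ be a projection of
$\calP_{2n}$ onto $\calP_n$. By \eqref{eq:bw} we have
$|(Lu_\theta)(\psi(re^{i\theta}))|\leq C\|L\|$. On the other hand,
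\[
\frac1{2\pi}\int_0^{2\pi}(Lu_\theta)(\psi(re^{i\theta}))\,d\theta
=\sum_{k=0}^{2n}H_k\,a_k(LV_k).
\]
The terms with $k>n$ vanish because $LV_k\in\calP_n$, and $LV_k=V_k$ for
$k\leq n$. In view of \eqref{eq:diagonal}, we conclude that
\[
C\|L\|\geq\sum_{j=1}^n\frac1{jn^3}\binom{n-j+3}3
\geq\frac1{48}\sum_{1\leq j\leq(n+1)/2}\frac1j\geq c\log(n+1).\qedhere
\]
\end{proof}

\section{Quasidisks and interpolation}\label{sec:last}
\noindent We keep the notation of Section~\ref{sec:levels}. Three standard
properties of a closed quasidisk $K$ will be used, see \cite{aim,gh}.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Any two points $z,z'\in K$ are joined in $K$ by a path of length at most
$C_K|z-z'|$.
\item The map $\psi$ extends to a quasiconformal homeomorphism of $\bC$. The
extension is quasisymmetric and locally H\"older continuous.
\item There is $\eta=\eta(K)>0$ such that the areas of every disk $\Delta$ and
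every measurable $E\subset\Delta$ satisfy
$|\psi(E)|\leq C_K(|E|/|\Delta|)^\eta|\psi(\Delta)|$.
\end{enumerate}
The use of a primitive and a kernel with a double pole in the next proof comes
from the work of Belyi \cite{belyi}. Representing coefficients by the
$\bar\partial$-derivative of an extension is the method of Dyn'kin
\cite{dynkin}.

\begin{proof}[Proof of Theorem \ref{thm:quasidisk}]
We first improve Lemma~\ref{lem:collar} to
\begin{equation}\label{eq:collar-q}
I_z(r)\leq C_Kn,\qquad z\in\partial K.
\end{equation}
Write $z=\psi(w_0)$ with $|w_0|=1$, and let $\Delta_j=\Delta(w_0,2^j/n)$. The sets
$U_n\cap\Delta_j\setminus\Delta_{j-1}$, $j\geq0$, cover $U_n$, and
$|U_n\cap\Delta_j|\leq C2^{-j}|\Delta_j|$. By quasisymmetry,
$|\psi(\Delta_j)|\leq C_K|\psi(w)-z|^2$ for $w\notin\Delta_{j-1}$. So by (c), the
$j$th set contributes at most $C_K2^{-j\eta}$ to the area integral in
Lemma~\ref{lem:collar}. Summing over $j$ proves \eqref{eq:collar-q}.

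Squaring \eqref{eq:generating} gives
\[
W_z(w)\coloneqq\left(\frac{w\psi'(w)}{\psi(w)-z}\right)^2
=\sum_{k=0}^\infty(k+1)Q_k(z)w^{-k},
\]
and $Q_k$ has exact degree $k$. Let $f$ be a polynomial, and let $F$ be a
primitive of $f$ which vanishes at some point of $K$. Cauchy's formula for
$F'$, after the substitution $\zeta=\psi(w)$, reads
\[
f=\sum_{k}(k+1)\beta_kQ_k,\qquad
\beta_k=\frac1{2\pi i}\int_{|w|=9}\frac{F(\psi(w))}{\psi'(w)}\frac{dw}{w^{k+2}}.
\]
The sum is finite, so the coordinates of $f$ are $b_k(f)=(k+1)\beta_k$.

By (a), $F$ is Lipschitz on $K$ with constant $C_K\|f\|_K$. We extend $F|_K$ to a
Lipschitz function on $\bC$ and multiply by a cutoff. This gives a function
$\tilde F$, with Lipschitz constant $C_K\|f\|_K$, which equals $F$ on $K$ and
vanishes where $\dist(\zeta,K)\geq D$. By \eqref{eq:green}, $\tilde F\circ\psi$
vanishes for $|w|\geq8$. The function
\[
u=\frac{(F-\tilde F)\circ\psi}{\psi'}
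\]
is locally Lipschitz in $|w|>1$. Since $F-\tilde F=O(\dist(\cdot,K))$ near $K$,
\eqref{eq:koebe} shows that $u(w)\to0$ uniformly as $|w|\to1$. Moreover,
$\bar\partial u=-((\bar\partial\tilde F)\circ\psi)\,\overline{\psi'}/\psi'$, so
$|\bar\partial u|\leq C_K\|f\|_K$ almost everywhere. By Green's formula,
\[
\beta_k=\frac1\pi\int_{1<|w|<8}\bar\partial u(w)\,w^{-k-2}\,dA(w).
\]
In particular, each $b_k$ extends to a bounded functional on $P(K)$.

Fix $z\in\partial K$, which suffices by the maximum principle. Write $W=W_z$ and
$W_n=\sum_{k\leq n}(k+1)Q_k(z)w^{-k}$, and let $\|\cdot\|_t$ be the
$L^1(d\theta)$ norm on $|w|=t$. The formula for $\beta_k$ gives
\begin{equation}\label{eq:kernel-q}
|\Sigma_nf(z)|\leq C_K\|f\|_K\int_1^8\|W_n\|_t\,dt.
\end{equation}
By \eqref{eq:collar-q} we have $\|W\|_r\leq C_Kn$, and therefore
\[
\|W_n\|_r+\|W-W_n\|_r\leq C_Kn\log(n+1).
\]
If $1<t\leq r$, then $\|W_n\|_t\leq r^n\|W_n\|_r$, because $w^nW_n$ is a
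polynomial. If $t\geq r$, then $\|W-W_n\|_t\leq(r/t)^{n+1}\|W-W_n\|_r$. Hence
\[
\int_1^8\|W_n\|_t\,dt\leq C_K\log(n+1)+\int_r^8\|W\|_t\,dt.
\]
The last integral is at most a constant times the integral of $|\zeta-z|^{-2}$
over $\psi(\{r<|w|<8\})$. By \eqref{eq:range}, this is at most $C\log(n+1)$.
The theorem now follows from \eqref{eq:kernel-q} and the density of the
polynomials in $P(K)$.
\end{proof}

\begin{rem}
Properties (b) and (c) were needed only for \eqref{eq:collar-q}. With
Lemma~\ref{lem:collar} in its place, the same proof gives
$\|\Sigma_n\|\leq C_K\log^2(n+1)$ on every continuum with property (a).
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:interpolation}]
Let $\Lambda$ be the left-hand side of \eqref{eq:interpolation}, and put
\[
q(z)=\prod_{j=0}^n(z-z_j),\qquad\nu=\sum_{j=0}^n\frac{\delta_{z_j}}{q'(z_j)}.
\]
Then $\hat\nu=1/q=O(\zeta^{-n-1})$ at infinity, so $\nu$ annihilates
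$\calP_{n-1}$. Let $\zeta\in\Gamma_r$. Applying \eqref{eq:bw} to
$\sum_j\epsilon_j\ell_j$ with suitable unimodular $\epsilon_j$, and then using
\eqref{eq:range}, we get
\[
e\Lambda\geq\sum_{j=0}^n|\ell_j(\zeta)|
=|q(\zeta)|\sum_{j=0}^n\frac1{|q'(z_j)|\,|\zeta-z_j|}
\geq\frac{\|\nu\|}{3D|\hat\nu(\zeta)|}.
\]
Thus $\|\nu\|\leq3eD\Lambda|\hat\nu|$ on $\Gamma_r$. Integrating over $\Gamma_r$
and using Lemma~\ref{lem:cauchy} gives
\[
\|\nu\|\operatorname{length}(\Gamma_r)\leq CD\Lambda\log(n+1)\|\nu\|,
\]
which is \eqref{eq:interpolation}.

Now let $\partial K$ be the Koch snowflake, scaled so that $D=1$. It is a
quasicircle, so by (b) there is $\alpha>0$ such that every point of
$\partial K$ lies within $\epsilon=Cn^{-\alpha}$ of $\Gamma_r$. It follows that
$\partial K$ can be covered by at most
$1+\operatorname{length}(\Gamma_r)/\epsilon$ disks of radius $2\epsilon$. Any such
cover has at least $c\epsilon^{-d}$ members, where $d=\log4/\log3$. Hence
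$\operatorname{length}(\Gamma_r)\geq cn^{\alpha(d-1)}$ for large $n$. Since also
$\Lambda\geq1$, the second assertion holds with $\gamma=\alpha(d-1)/2$.
\end{proof}

\end{document}
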